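\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{homotopy_theorem}{Homotopy Theorem}
\newtheorem*{monodromy_theorem}{Monodromy Theorem}
\newtheorem*{hurwitz_theorem}{Hurwitz Variety Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\Sh{{\mathcal S}}
\def\PP{{\mathcal P}}
\def\TT{{\mathcal T}}
\def\Mod{\mathrm{Mod}}
\def\Mon{\mathrm{Mon}}
\def\Homeo{\mathrm{Homeo}}
\def\CAT{\mathrm{CAT}}
\def\st{\mathrm{st}}
\DeclareMathOperator{\inte}{int}

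\begin{document}

\title{Slices and Casings: the shift locus is aspherical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sh_d$ be the shift locus, consisting of the monic centered polynomials of
degree $d$ all of whose critical points escape to infinity. We prove that $\Sh_d$ is a
$K(\pi,1)$ for every $d$. Calegari had shown this for $d\le 4$.

We also prove his Monodromy Conjecture, that $\pi_1(\Sh_d)$ embeds in the mapping
class group of a disk minus a Cantor set, and we find the image: it is the centralizer
of one explicit endomorphism of a free group. The same method shows that every
component of a Hurwitz variety of polynomials is a $K(\pi,1)$ for an explicit
subgroup of a braid group.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $d\ge 2$, and call a polynomial {\em normalized} if it has the form
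$z^d+a_2z^{d-2}+\cdots+a_d$. The {\em shift locus} $\Sh_d\subset\C^{d-1}$ consists of the
normalized polynomials whose critical orbits all tend to infinity.

The main theorem of Calegari's paper \cite{Butcher} says that $\Sh_d$ is homotopy
equivalent to a complex of dimension $d-1$, that $\Sh_3$ and $\Sh_4$ are $K(\pi,1)$s, and
that for $d=3$ the complex can be taken locally $\CAT(0)$. He suggests that
asphericity should hold in all degrees. We prove that it does.

\begin{homotopy_theorem}
For every $d\ge 2$ the shift locus $\Sh_d$ is a $K(\pi,1)$. Its fundamental group has
cohomological dimension exactly $d-1$.
\end{homotopy_theorem}

We can also say which group $\pi$ is. The Julia set $K$ of a polynomial $f_0\in\Sh_d$ is
a Cantor set, and a loop in $\Sh_d$ braids it. This defines a monodromy homomorphism
from $\pi_1(\Sh_d)$ to the mapping class group $\Mod(K)$ of a large disk minus $K$.
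The group $\Mod(K)$ acts faithfully on the free group $\Pi:=\pi_1(\C-K)$, and $f_0$
induces an endomorphism $\varphi$ of $\Pi$.

\begin{monodromy_theorem}
For every $d\ge 2$ the monodromy $\pi_1(\Sh_d,f_0)\to\Mod(K)$ is injective. Its image
consists of exactly those mapping classes whose action on $\Pi$ commutes with $\varphi$.
\end{monodromy_theorem}

Injectivity is the Monodromy Conjecture of \cite[Conj.~10.2]{Butcher}. The
endomorphism is easy to write down. For suitable $f_0$, the group $\Pi$ has a generator
$x_w$ for each finite word $w$ in the letters $1,\dots,d$, with relations
$x_w=x_{w1}\cdots x_{wd}$, and $\varphi(x_{aw})=x_w$ for each letter $a$. Among the
consequences of the theorem are that $\pi_1(\Sh_d)$ is left-orderable and residually
finite.

Calegari cuts $\Sh_d$ into pieces which are iterated bundles of {\em Hurwitz varieties}.
These are spaces of normalized polynomials with prescribed ramification over a
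fixed finite set $Q$. He proves that they are aspherical in degree $3$, and asks about
the general case \cite[Question~9.18]{Butcher}.

\begin{hurwitz_theorem}
Every component of every Hurwitz variety is a $K(\pi,1)$. Its fundamental group at
$f$ is the stabilizer of $f_*:\pi_1(\C-f^{-1}Q)\to\pi_1(\C-Q)$ in the braid group of
the finite set $f^{-1}Q$.
\end{hurwitz_theorem}

These statements collect Theorems~\ref{thm:hurwitz}, \ref{thm:aspherical} and
\ref{thm:centralizer} and Corollary~\ref{cor:group}. We do not extend the $\CAT(0)$
statement to higher degree; see Remark~\ref{rem:cat0}.

\medskip

The proofs do not use the decomposition of $\Sh_d$ into pieces. They begin from the
fact that the space of continuous maps between aspherical surfaces, with fixed boundary
values, has contractible components. In \S\ref{sec:slices} we show that for planar
surfaces of the relevant type the same is true of the space of branched covers. The
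method is to cut the target along systems of arcs called {\em slices}. This is already
enough for Hurwitz varieties.

For the shift locus we must also make sure that critical points escape. Escape can be
certified by a nested sequence of {\em casings}, which are finite unions of disks covering
$K$, such that the preimage of each casing lies in the next. Slicing respects such a
certificate. Moreover casings have joins, and these let us pass from one certificate
to any other. In this way a sphere in $\Sh_d$ is contracted through branched covers with
escaping critical points, and the contraction is then straightened back into $\Sh_d$.

\subsection{Other Work}

The closest work is Calegari's \cite{Butcher}, surveyed in \cite{Sausages}. Injectivity
of the monodromy in degree $3$ is announced there as a theorem of Bavard, Calegari and He
\cite[Thm.~10.1]{Butcher}. The cubic shift locus was analyzed earlier by Branner and
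Hubbard \cite{BH}. Blanchard, Devaney and Keen \cite{BDK} proved that $\pi_1(\Sh_d)$ maps
onto the group of homeomorphisms of $K$ commuting with $f_0$. The Monodromy Theorem is
a braided counterpart of their result, in which the map becomes an isomorphism. The
upper bound $d-1$ on the dimension is not new: it is \cite[Thm.~8.12]{Butcher}, and also
follows from DeMarco's theorem \cite{DeMarco} that $\Sh_d$ is Stein.

The unramified Hurwitz varieties, where $Q$ consists of regular values, are the subject
of recent work of Postel-Vinay \cite{PV1,PV2} on generalizations of the dual braid
complex. No priority is claimed for the Hurwitz Variety Theorem in that case.
For the related equicritical strata of polynomials, Huxford and Salter \cite{HS} showed
that braid monodromy can fail to be injective.

Several ideas below are borrowed. Deforming a single map of surfaces to a branched cover
is classical; see Edmonds \cite{Edmonds}. Handling families with parallel
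hypersurfaces, each transverse over part of the parameter space, is a device of
Hatcher \cite{Hatcher}. Casings of a finite set form the lattice studied by Bessis
\cite{Bessis}, and contracting a complex by lattice operations with translates of a fixed
element is familiar from Garside theory \cite{Bestvina}. The straightening lemma is a
parametrized form of the realization theorem of DeMarco and McMullen
\cite[Thm.~7.1]{DM}.

\section{The shift locus}

\subsection{Conventions}

We write $\D_R$ for the closed disk of radius $R$ about $0$, and $\D:=\D_1$. The notation
$V\Subset U$ means $V\subset\inte U$. Homeomorphisms and embeddings of surfaces preserve
orientation. Spaces of maps have the compact-open topology, and a {\em family} is
parametrized continuously by a compact polyhedron. {\em Contractible} means nonempty and
path connected, with trivial homotopy groups.

The fundamental group of the complement of a compact set in $\C$ is based at a
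half-plane $\mathrm{Re}\,z\gg 0$. A map asymptotic to $z^m$ at infinity takes large
positive numbers into this half-plane, so it induces a well-defined homomorphism. If
$A\subset\C$ is a finite set or a Cantor set, $\Mod(A)$ is the group of isotopy classes of
homeomorphisms of a large disk which preserve $A$ and fix the boundary pointwise. We
extend these by the identity to $\C$. For $|A|=n$ this is the braid group $B_n$.

We use the following standard facts.
\begin{enumerate}
\item[(S1)] Let $\Sigma$ be a compact connected planar surface, or a closed disk minus
a finite set or Cantor set in its interior. The identity component $\Homeo_0(\Sigma)$ of
the group of homeomorphisms fixing $\partial\Sigma$ pointwise is contractible
\cite{Hamstrom,Yag2}.
\item[(S2)] A family of isotopies of a compact polyhedron in the interior of a surface,
fixed on a subpolyhedron, extends to a family of ambient isotopies with compact support
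in the interior \cite{Yag1}. In particular, a family of parametrized Jordan curves over a
simplex bounds a family of parametrized disks.
\item[(S3)] Evaluation at $1$ is a homotopy equivalence from the space of embeddings
$(\D,0)\to(\C,0)$ to $\C^*$ \cite{Kneser,Kister}.
\item[(S4)] Homotopic nontrivial simple closed curves in a surface are ambient isotopic,
and $\Mod(A)$ acts faithfully on $\pi_1(\C-A)$ \cite{Epstein,HMV}.
\item[(S5)] Let $(L,L_0)$ be a finite CW pair with $L$ connected and $L_0\neq\emptyset$, and
let $Y$ be aspherical. The space of extensions to $L$ of a map $L_0\to Y$ has
contractible components. If $L_0$ is connected, these correspond to the homomorphisms
$\pi_1L\to\pi_1Y$ compatible with the given one on $\pi_1L_0$.
\end{enumerate}

For a vertex $v$ of a simplicial complex, let $\st(v)$ be its closed star in the
barycentric subdivision.

\begin{lemma}[Carriers]\label{lem:carrier}
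Let $Z$ be a finite simplicial complex with a subcomplex $Z_0$. Suppose each vertex $v$ is
assigned a subspace $X_v$ of a space $X$, and that $X_\sigma:=\bigcap_{v\in\sigma}X_v$ is
contractible for each simplex $\sigma$. Then any map $Z_0\to X$ taking each
$\st(v)\cap Z_0$ into $X_v$ extends to a map $Z\to X$ taking each $\st(v)$ into $X_v$.
\end{lemma}
\begin{proof}
Extend over the skeleta of the barycentric subdivision, sending the simplex
$\sigma_0\subset\cdots\subset\sigma_p$ into $X_{\sigma_0}$.
\end{proof}

\begin{construction}[Cutoff]\label{con:cutoff}
Fix a smooth function $\chi$ equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Suppose
$w(z)=z+O(1/z)$ is holomorphic near infinity. For large $R$, uniformly in families, the
{\em cutoff}
$$\kappa(z):=z+\chi(|z|/R)\,(w(z)-z)$$
is $C^1$ close to the identity, and so is a diffeomorphism of $\C$. It is the identity on
$\D_{R/2}$ and equals $w$ for $|z|\ge R$.
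\end{construction}

\subsection{Monodromy}

For $f\in\Sh_d$ the Julia set $J_f$ is a Cantor set, and $\Omega_f:=\C-J_f$ is the basin of
infinity. There is a unique germ $w_f(z)=z+O(1/z)$ with $f(w_f(z))=w_f(z^d)$, the
{\em inverse B\"ottcher map}. The Green's function $G_f(z):=\lim d^{-n}\log^+|f^n(z)|$ is
continuous in $(f,z)$, vanishes exactly on $J_f$, and satisfies $G_f\circ f=d\,G_f$ and
$G_f(w_f(z))=\log|z|$.

Fix a base point $f_0\in\Sh_d$, and set
$$K:=J_{f_0},\qquad \Pi:=\pi_1(\C-K),\qquad \varphi:=(f_0)_*:\Pi\to\Pi.$$
Julia sets move holomorphically over $\Sh_d$, and locally this motion extends to the plane
with compact support \cite{BR}. So a path $f_t$ starting at $f_0$ is covered by a
compactly supported isotopy $\eta_t$, starting at the identity, with $\eta_t(K)=J_{f_t}$.
For a loop, the class of $\eta_1$ is the {\em monodromy}, and we obtain
$\Mon:\pi_1(\Sh_d,f_0)\to\Mod(K)$. The maps $\eta_t^{-1}f_t\eta_t$ of $\C-K$ all induce
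$\varphi$. Hence the image of $\Mon$ commutes with $\varphi$.

\begin{example}[The endomorphism]
Let $f_0(z)=z^d+c$ with $|c|$ large. There is a round disk $U\supset K$, not containing $c$,
whose preimage consists of $d$ disks $D_a\Subset U$. Join these to the base point using
the lifts of a ray from $U$ to infinity which avoids $c$, followed by arcs of large circles.
Then $\Pi$ is the free product of the groups $\Pi_a:=\pi_1(D_a-K)$, and $\varphi$ maps each
$\Pi_a$ isomorphically to $\Pi$, taking $[\partial D_a]$ to $x_\emptyset:=[\partial U]$.
Define $x_{aw}\in\Pi_a$ inductively by $\varphi(x_{aw})=x_w$. The $x_w$ with $|w|=n$ form a
basis of $\pi_1(\C-f_0^{-n}U)$, and $x_w=x_{w1}\cdots x_{wd}$. This is the description given
in the introduction.
\end{example}

\subsection{Markings}

\begin{definition}[Marking]
Fix $R>1$ with $K\Subset\D_R$. A {\em marking} of $f\in\Sh_d$ is a homeomorphism $\psi$ of
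$\C$, equal to $w_f$ for $|z|\ge R$, such that $\psi(K)=J_f$ and such that
$g:=\psi^{-1}f\psi$ induces $\varphi$ on $\Pi$.
\end{definition}

Such a map $g$ agrees with $f_0$ on $K$. Indeed, winding numbers identify $H_1(\C-K)$ with
the group of locally constant functions $K\to\Z$. For a small clopen set $A\subset K$, the
map $g$ takes the indicator function of $A$ to that of $g(A)$. So $g(A)=f_0(A)$ for all such $A$.

\begin{lemma}[Marking a sphere]\label{lem:marking}
Let $f_t$, $t\in S^k$, be a family in $\Sh_d$ based at $f_0$. Suppose $k\ge2$, or $k=1$ and
the monodromy is trivial. Then for large $R$ there is a family of markings $\psi_t$ of $f_t$.
\end{lemma}
\begin{proof}
The homeomorphisms supported in a fixed large disk and taking $K$ to $J_{f_t}$ form a
principal bundle over $S^k$. Its group has contractible components by (S1), so it has a
section $\eta_t$, which we take to be the identity at the base point. Put
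$\psi_t:=\kappa_t\eta_t$, where $\kappa_t$ is the cutoff of $w_{f_t}$. The endomorphism induced
by $\psi_t^{-1}f_t\psi_t$ is locally constant in $t$, so it is $\varphi$.
\end{proof}

\section{Branched covers}

A {\em branched cover} is a map of oriented surfaces which has the form $z\mapsto z^m$ in
suitable oriented topological charts near each point. For compact surfaces with boundary, we require it to take
interior to interior, and boundary to boundary by a covering map.

For $R>1$ let $\PP_R$ be the space of branched covers $g:\C\to\C$ with $g(z)=z^d$ for
$|z|\ge R$. Such a map takes $\Delta':=\D_R$ onto $\Delta:=\D_{R^d}$. There are two ways to turn
$g$ into a polynomial. The first ignores dynamics and the second does not.

\begin{lemma}[Factorization]\label{lem:factor}
Each $g\in\PP_R$ is uniquely $p\circ h$, where $p$ is a normalized polynomial and $h$ is a
homeomorphism of $\C$ which is holomorphic for $|z|>R$, with $h(z)=z+O(1/z)$. Both $p$ and
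$h$ depend continuously on $g$.
\end{lemma}
\begin{proof}
For existence and uniqueness, pull back the complex structure by $g$ and uniformize.

Suppose $g_n=p_nh_n$ converges to $g$. Univalent functions $z+O(1/z)$ on $|z|>R$ form a
compact family. So along a subsequence $h_n$ converges there, and $p_n$ converges to a
normalized polynomial $p'$. Under a monic polynomial of degree $d$, the preimage of a disk of radius
$\epsilon$ is covered by $d$ disks of radius $\epsilon^{1/d}$, so its components are
uniformly small. Hence the $h_n$ are equicontinuous. A further subsequence converges to a
map $h'$ with $g=p'h'$, and in particular $h'$ has finite fibers.

Suppose $h'(x)=h'(y)$ with $x\ne y$, and let $c$ be any small circle about $x$. Then $h_n(c)$
separates $h_n(x)$ from $h_n(y)$, so it meets the segment between them. In the limit, $c$
meets the fiber of $h'$ through $x$. This contradicts finiteness. So $h'$ is a
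homeomorphism, and $(p',h')=(p,h)$ by uniqueness.
\end{proof}

For $g\in\PP_R$ let $\Omega_g$ be the set of points whose orbits tend to infinity. Let
$\TT_R\subset\PP_R$ consist of the maps $g$ whose critical points all lie in $\Omega_g$.

\begin{lemma}[Straightening]\label{lem:straighten}
For each $g\in\TT_R$ there is a unique pair consisting of $f\in\Sh_d$ and a homeomorphism
$h:\Omega_g\to\Omega_f$, holomorphic of the form $z+O(1/z)$ near infinity, with $hg=fh$.
The polynomial $f$ depends continuously on $g$. So does $h$, uniformly on compact subsets
of $\Omega_g$.
\end{lemma}
\begin{proof}
There is a unique complex structure on $\Omega_g$ which is standard for $|z|>R$ and makes $g$
holomorphic. Any $h$ as in the statement is conformal for this structure. By Koebe's
theorem, $\Omega_g$ has a conformal embedding $h$ in $\C$ with $h(z)=z+O(1/z)$. Let $F$ be
the complement of the image.

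Choose $r>R$ so that $\partial\D_r$ misses the critical orbits. Then $V_n:=g^{-n}(\D_r)$ is a
finite union of disjoint disks, and $V_{n+1}\Subset V_n$. Some $V_N$ contains no critical
value, so for $n\ge N$ the map $g^{n-N}$ takes each disk of $V_n$ homeomorphically to a disk of $V_N$.
Pulling back collars of $\partial V_N$ gives an annulus in each disk of $V_n$ which
surrounds the part of $V_{n+1}$ in that disk, and these annuli have moduli bounded below.

A compact set cut out by nested annuli, with divergent sums of moduli along every nested
sequence, has absolute area zero \cite[Thm.~2.16]{McMullen}. A set of absolute area zero is
removable for holomorphic functions with finite Dirichlet integral near it \cite{AB}. This
applies to $F$. It follows that any two normalized conformal embeddings of $\Omega_g$
coincide. It also follows that $hgh^{-1}$, which is at most $d$ to $1$ and bounded near $F$,
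extends to a normalized polynomial $f$. Its basin of infinity is $h(\Omega_g)$ and contains
all $d-1$ critical points.

Suppose $g_n\to g$ in $\TT_R$, with straightenings $(f_n,h_n)$. Along a subsequence $h_n$
converges on $|z|>R$ and $f_n\to f'$. A compact subset of $\Omega_g$ is carried into $|z|>R$
by some $g^N$, and on it $f_n^Nh_n=h_ng_n^N$ converges uniformly. Exactly as in
Lemma~\ref{lem:factor}, the $h_n$ are locally equicontinuous and any limit
$h':\Omega_g\to\C$ is injective. It is holomorphic, because it is continuous and
$(f')^Nh'=h'g^N$. So $h'=h$ and $f'=f$.
\end{proof}

If $\psi$ is a marking of $f$, then $\psi^{-1}f\psi$ lies in $\TT_R$ and its straightening is $(f,\psi)$.

\section{Slices}\label{sec:slices}

\begin{definition}[Casing]
Let $A$ be a finite set or a Cantor set. A {\em casing} of $A$ is a finite union $U$ of
disjoint closed disks, each meeting $A$, with $A\Subset U$. We write $P(U):=\pi_1(\C-U)$.
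Since every disk meets $A$, this is a subgroup of $\pi_1(\C-A)$.
\end{definition}

Fix $u\in\PP_R$ and a nonempty finite set $Q\Subset\Delta$, and put $Q':=u^{-1}Q$. Let $X(u,Q)$
be the space of $g\in\PP_R$ which satisfy $g^{-1}Q=Q'$ and induce the same homomorphism
$$u_*:\pi_1(\C-Q')\to\pi_1(\C-Q)$$
as $u$. By abelianizing, one sees that $g$ and $u$ have the same values and local degrees
at the points of $Q'$.

\begin{theorem}[Slicing]\label{thm:slicing}
\leavevmode
\begin{enumerate}
\item The space $X(u,Q)$ is contractible.
\item Suppose $Q$ contains no critical value of $u$. Let
$$\Delta\Supset U_1\Supset\cdots\Supset U_r\quad\text{and}\quad
\Delta'\Supset U'_1\Supset\cdots\Supset U'_r$$
be casings of $Q$ and of $Q'$ with $u_*P(U'_j)\subset P(U_j)$ for all $j$. Then the subspace
of $X(u,Q)$ defined by
\begin{equation}\label{eq:admissible}
g^{-1}(U_j)\subset\inte U'_j\qquad(1\le j\le r)
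\end{equation}
is contractible.
\end{enumerate}
\end{theorem}

The proof takes up the rest of this section. We treat the two cases together, with $r=0$ in
case (1). Call a continuous map, defined on a closed subset of $\C$, {\em admissible} if it
satisfies \eqref{eq:admissible}. This is an open condition in the uniform topology. The map
$u$ need not be admissible.

Let $B$ be a closed ball of dimension $\ge0$, and let $g_t$, $t\in\partial B$, be an admissible
family in $X(u,Q)$. We must extend it over $B$, and we are free to homotope it first. When $B$ is a
point this proves that the space is nonempty.

After postcomposing everything with a homeomorphism supported in $\Delta$, we may assume that
$Q\subset\R$ and that every disk of every $U_j$ is round and centered on $\R$. This is possible
because any nesting pattern of disks can be realized by intervals.

\subsection{Standardizing the boundary}

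We modify the $g_t$ and $u$ by homotopies in $X(u,Q)$ which preserve admissibility.

Let $a_s$ be a radial isotopy, supported very near $\partial\Delta'$, which pushes points outwards.
Define $b_s$ by $b_s(z^d)=a_s(z)^d$. Replacing each map $g$ by $b_s^{-1}ga_s$, we arrange that it
equals $z^d$ outside a slightly smaller disk $\Delta_0'\Subset\Delta'$. Write $\Delta_0$ for the image
of $\Delta_0'$.

Choose small disjoint closed disks $E_x$ about the points $x\in Q'$, contained in the interiors of
$\Delta_0'$ and of all the $U_j'$. Let $D_q$ be the closed disk of radius $\epsilon$ about $q\in Q$.
By Lemma~\ref{lem:factor} the critical values of $g_t$ vary continuously, and their
multiplicity at $q$ is constant. So for small $\epsilon$ the following hold for all of our maps
$g$. The $D_q$ are disjoint and lie in the interiors of $\Delta_0$ and of all the $U_j$; there is no
critical value in $D_q-q$; and the component of $g^{-1}(D_q)$ containing $x$ lies in $\inte E_x$.

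Fix $x\in Q'$, with image $q$ and local degree $m$, and fix a path in $\C-Q'$ from the base point to
$\partial E_x$. Consider pairs $(e,\gamma)$, where $e:(\D,0)\to(\inte E_x,x)$ is an embedding, and
$\gamma$ is the fixed path followed by a homotopy class of paths in $E_x-x$ ending at $e(1)$. By
(S3) the space of pairs is contractible. Say that a pair is {\em adapted} to $g$ if
$g(e(z))=q+\epsilon z^m$. The pairs adapted to $g$ are obtained from any one of them by
rotating through multiples of $2\pi/m$.

Choose a pair adapted to $u$, and let $\delta$ be the image of its path under $u$. The class of
$\gamma\cdot e(\partial\D)\cdot\gamma^{-1}$ is the same for all pairs, and $g_*=u_*$. So for a pair
adapted to $g$ we have
$$g(\gamma)\,c^m\,g(\gamma)^{-1}\simeq\delta\,c^m\,\delta^{-1},\qquad c:=\partial D_q .$$
Since $\pi_1(\C-Q)$ is free and $c$ is not a proper power, $g(\gamma)\simeq\delta c^n$ for some $n$.
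Rotation through $2\pi/m$ changes $n$ by one. Thus exactly one pair adapted to $g$ has
$g(\gamma)\simeq\delta$. For $g=g_t$ this pair varies continuously with $t$, by
Lemma~\ref{lem:factor}.

Homotope these pairs, for $u$ and all the $g_t$, to a single pair $(e_x,\gamma_x)$ with $e_x$
affine. By (S2), cover this homotopy by isotopies of $E_x$ fixing $\partial E_x\cup\{x\}$, and
precompose our maps with their inverses. Do this for every $x$, and put
$$S_0:=\Delta_0-\bigcup\inte D_q,\qquad S_0':=\Delta_0'-\bigcup\inte e_x(\D).$$
Now $g_t$ and $u$ agree outside the interior of $S_0'$. As maps $S'_0\to S_0$ they agree on
$\pi_1$ and on the classes of the paths $\gamma_x$. Since $S_0$ is aspherical, they are homotopic rel
$\partial S_0'$.

\subsection{Extending by continuous maps}

Let $M$ be the space of continuous maps $S'_0\to S_0$ homotopic to $u$ rel boundary. It is
contractible by (S5). We claim that its admissible subspace is contractible too.

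Put $W_j':=\Delta'_0-\inte U'_j$ and $W_j:=\Delta_0-U_j$. These are connected aspherical surfaces,
and a map is admissible when it takes each $W_j'$ into $W_j$. Let $M_j$ be the space of maps
$W'_j\to W_j$ which equal $u$ on $\partial\Delta_0'$, induce $u_*|P(U'_j)$, and take $W'_i$ into $W_i$ for $i\le j$.
Let $M_0$ be a point. Restriction $M_j\to M_{j-1}$ is a fibration. Its fibers are contractible,
by (S5) and the hypothesis $u_*P(U_j')\subset P(U_j)$. So $M_r$ is contractible.

The larger space $\hat M$ of maps $W'_r\to S_0$ which equal $u$ on $\partial\Delta'_0$ and induce
$u_*|P(U'_r)$ is also contractible. The admissible subspace of $M$ is the preimage of $M_r$ under the
fibration $M\to\hat M$, and the claim follows.

Hence $g_t$ extends to a family of admissible continuous maps $\phi_t\in M$, $t\in B$. We take
this family to be radially constant on a collar of $\partial B$.

It is convenient to enlarge the surfaces. Let $S$ be $\Delta$ minus the open disks of radius
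$\epsilon/2$ about the points of $Q$, and let $S':=u^{-1}(S)$. We call the removed disks, and
their preimages, {\em holes}. Extend $\phi_t$ by $u$ to a map $S'\to S$. Then
$\phi_t^{-1}(\partial S)=\partial S'$, and near $\partial S'$ the map $\phi_t=u$ is an
orientation-preserving local diffeomorphism.

\subsection{Slicing}

For $|y|<\epsilon/2$ define the {\em slice}
$$L_y:=\begin{cases} S\cap\{\mathrm{Re}\,z\in Q+y\}&\text{in case (1),}\\
S\cap\{\mathrm{Im}\,z=y\}&\text{in case (2).}\end{cases}$$
Each slice is a finite union of proper arcs in $S$, and distinct slices are disjoint. We shall use
negative $y$ near $\partial B$, and positive $y$ in the interior.

Let $L_+$ be the union of the slices with $y>0$. Perturb $(t,z)\mapsto\phi_t(z)$ so that it is smooth on
the open set where $t\in\inte B$ and $\phi_t(z)\in L_+$. We do this keeping its values there in $L_+$,
making no change near $\partial S'$, and with an error that tends to zero at the frontier of the open set.
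A small enough perturbation preserves admissibility and the equality
$\phi_t^{-1}(\partial S)=\partial S'$. Nothing changes over the slices with $y<0$.

For $t\in\inte B$, Sard's theorem gives $y>0$ with $\phi_t$ transverse to $L_y$. For $t\in\partial B$
there is $y<0$ such that $L_y$ contains no critical value of $g_t$. Both conditions persist for
nearby $t$. So there are distinct slices $L_i:=L_{y_i}$ and a finite open cover $\{O_i\}$ of $B$
with the following property: for $t\in O_i$, the set $\phi_t^{-1}(L_i)$ is a compact $1$-manifold with
boundary $u^{-1}(\partial L_i)$, which moves by isotopy as $t$ varies. If $y_i>0$ we arrange that the
closure of $O_i$ lies in $\inte B$ and that transversality holds on this closure.

Discard the closed components of $\phi_t^{-1}(L_i)$, and call the remaining union of arcs $A_i(t)$.
Orient an arc $\alpha$ of $L_i$. This orients its preimage. The orientation points into $S'$ at
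the $d$ preimages of the initial point of $\alpha$, and out of $S'$ at the $d$ preimages of the terminal point.
So exactly $d$ arcs of $A_i(t)$ lie over $\alpha$, and each joins a preimage of one endpoint to
a preimage of the other.

Next we choose admissible maps $\beta_{i,t}:A_i(t)\to L_i$, continuous in $t\in O_i$, which agree with
$u$ at endpoints and take each arc homeomorphically to the arc $\alpha$ below it. If $y_i<0$, use
$\phi_t$ itself. If $y_i>0$, parametrize each arc of $A_i(t)$ proportionally to length, and compose with a
homeomorphism $[0,1]\to\alpha$ independent of $t$, chosen as follows. For those $j$ with
$\alpha\subset U_j$ there is nothing to check, because $\phi_t$ is admissible. For all the other $j$, the
set $\alpha\cap U_j$ lies in a fixed union of at most two disjoint proper subintervals of $\alpha$, each ending on a hole.
Choose the homeomorphism so that the preimages of these intervals are short enough to lie in $\inte U'_r$.

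\subsection{Filling in}

Triangulate $B$ so that each simplex $\sigma$ lies in some $O_i$, and let
$I(\sigma):=\{i:\sigma\subset O_i\}$. By induction over skeleta we construct admissible branched covers
$g_t:S'\to S$, equal to $u$ on $\partial S'$, such that
$$g_t=\beta_{i,t}\ \text{ on }A_i(t)\qquad\text{for }t\in\sigma,\ i\in I(\sigma).$$
The given family has this property on $\partial B$. Suppose $g_t$ is defined on $\partial\sigma$. Since
$I(\sigma)\subset I(\tau)$ for each face $\tau$, the displayed condition already holds there.

Consider the trivalent graphs
$$\Gamma'(t):=\partial S'\cup\bigcup_{i\in I(\sigma)}A_i(t),\qquad
\Gamma:=\partial S\cup\bigcup_{i\in I(\sigma)}L_i .$$
The maps $u$ and $\beta_{i,t}$ define an admissible covering $\Gamma'(t)\to\Gamma$, which
preserves the cyclic order of edges at each vertex.

The key point is that $\Gamma'(t)$ is connected and has no separating edge. In case (1), every arc
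joins a hole to $\partial\Delta'$, and every hole meets at least two arcs. In case (2), every hole of $S'$ has
exactly one incoming and one outgoing arc of $A_i(t)$, because $u$ is unramified over $Q$. Following
these arcs in either direction, we move monotonically through the holes of $S$ until we reach the outer
boundary. So in both cases every arc and every hole lies on an embedded path from $\partial\Delta'$ to itself.

It follows that the faces of $\Gamma'(t)$ in $S'$ are closed disks. The boundary of a face $F'(t)$
covers the boundary of a face $F$ of $\Gamma$ in $S$, preserving orientation, with some degree $m\ge 1$. For
$t\in\partial\sigma$, counting preimages gives $g_t^{-1}\Gamma=\Gamma'(t)$. So $g_t$ restricts to a branched
cover $F'(t)\to F$, and we can work one face at a time.

In case (2), a circle of $\partial U_j$ meets $F$ in at most one arc. Indeed, it meets the top and bottom faces
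once each, and its two crossings of a horizontal strip between slices are separated by a hole. So
$F\cap U_j$ is either all of $F$, or a disjoint union of half-disks cut off by proper arcs. As $j$ varies these
half-disks are nested or disjoint. We may therefore identify $F$ with $\D$ so that each half-disk
is cut off by a straight chord and misses $0$. In case (1), use any identification. By (S2), identify $F'(t)$ with $\D$,
continuously in $t\in\sigma$, so that the boundary map is $z^m$.

The space of branched covers $g:\D\to\D$ equal to $z^m$ on the boundary is contractible, by the
Alexander trick: replace $g$ by $\rho^mg(z/\rho)$ on $\D_\rho$ and by $z^m$ elsewhere, and let $\rho\to0$. So the family
$g_t:F'(t)\to F$ extends over $\sigma$. It remains to make the extension admissible.

If $F\subset U_j$, then $\partial F'(t)$ lies in the interior of a disk of $U'_j$, and therefore so does $F'(t)$.
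For the other $j$, we use the homeomorphisms $\lambda_s(z):=|z|^sz$ of $F=\D$, where $s\ge0$. For each of our
half-disks $C$ we have $\lambda_s^{-1}(C)\subset C$. Moreover $\lambda_s^{-1}(C)$ lies in any given neighborhood of
$C\cap\partial F$ once $s$ is large. Since $g_t$ is admissible on $\partial F'(t)=g_t^{-1}(\partial F)$,
compactness gives $s_0$ such that $\lambda_{s_0}g_t$ is admissible for all $t\in\sigma$. For $t$ in a neighborhood of
$\partial\sigma$ the map $g_t$ is already admissible, and hence so is $\lambda_sg_t$ for every $s\ge0$. Replace
$g_t$ by $\lambda_{s(t)}g_t$, where $s(t)\ge 0$ vanishes on $\partial\sigma$ and equals $s_0$ outside this neighborhood.

The maps on the faces preserve orientation, so they glue to a branched cover $S'\to S$. This completes
the induction. Finally, $g_t$ is homotopic to $\phi_t$ rel $\partial S'$: the two maps are homotopic on
$\Gamma'(t)$, the faces are disks, and $S$ is aspherical. So $g_t$, extended by $u$, is an admissible
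element of $X(u,Q)$. This proves Theorem~\ref{thm:slicing}. \qed

\section{Hurwitz varieties}

Fix a nonempty finite set $Q\subset\C$, and a partition of $d$ for each $q\in Q$. As in
\cite[Def.~9.12]{Butcher}, the associated {\em Hurwitz variety} $Y$ is the space of normalized
degree $d$ polynomials whose local degrees over each $q$ form the given partition. The sets $f^{-1}Q$ have
constant cardinality for $f\in Y$, so there is a monodromy homomorphism from $\pi_1(Y,f)$ to the braid group
$\Mod(f^{-1}Q)$.

\begin{theorem}[Hurwitz varieties]\label{thm:hurwitz}
Each component of $Y$ is a $K(\pi,1)$. Monodromy maps $\pi_1(Y,f)$ isomorphically onto
$\{\beta\in\Mod(f^{-1}Q): f_*\beta_*=f_*\}$.
\end{theorem}
\begin{proof}
Put $Q':=f^{-1}Q$. Let $f_t$, $t\in S^k$, be a family in $Y$ based at $f$, with trivial monodromy if $k=1$.
As in Lemma~\ref{lem:marking}, there is a family of compactly supported homeomorphisms $\eta_t$ with
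$\eta_t(Q')=f_t^{-1}Q$. Let $\kappa_t$ be the cutoff of the germ $w_t(z)=z+O(1/z)$ which solves
$f_t(w_t(z))=z^d$. For large $R$ the maps $f_t\kappa_t\eta_t$ lie in a single space $X(u,Q)$, which is
contractible by Theorem~\ref{thm:slicing}(1). Taking the polynomial factor in Lemma~\ref{lem:factor}
is a continuous map $X(u,Q)\to Y$, and it sends $f_t\kappa_t\eta_t$ to $f_t$. So the family $f_t$ is
null-homotopic. This proves asphericity and injectivity.

If a loop $f_t$ is covered by an isotopy $\eta_t$, then $f_t\eta_t$ is a homotopy from $f$ to $f\eta_1$ through
maps $\C-Q'\to\C-Q$. So the monodromy stabilizes $f_*$. Conversely, suppose $f_*\beta_*=f_*$, and let $\kappa$ be
the cutoff associated to $f$. Then $f\kappa$ and $f\kappa\beta$ are joined by a path in $X(f\kappa,Q)$. Factor this
path as $p_th_t$. Then $p_t$ is a loop in $Y$, and $h_t$ is an isotopy from $\kappa$ to $\kappa\beta$, asymptotic to the
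identity at infinity, with $h_t(Q')=p_t^{-1}Q$. So the monodromy of $p_t$ acts on $\pi_1(\C-Q')$ as $\beta$ does, and
it equals $\beta$ by (S4).
\end{proof}

\begin{example}[Star of David]
Take $d=3$, and let $Q$ consist of two regular values. The theorem says that the fundamental group of this
variety embeds in $B_6$. This is the case left open in \cite[Example~10.3]{Butcher}.
\end{example}

\section{Casings}

We return to the Cantor set $K\Subset\Delta'$. Give $\Delta'-K$ a complete hyperbolic metric with
geodesic boundary, by gluing copies of one pair of pants. For a casing $U$ of $K$, let $U^*$ be the casing
bounded by the geodesic representatives of the curves in $\partial U$. If $U$ is a single disk, this means
$U^*=\Delta'$. We have $P(U^*)=P(U)$. Since disjoint simple curves have disjoint or equal geodesic
representatives, $V\subset U$ implies $V^*\subset U^*$.

\begin{definition}[Join]
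For casings $U,V$ of $K$, let $F$ be the casing obtained from $U^*\cup V^*$ by filling in its bounded
complementary regions. The {\em join} of $U$ and $V$ is $U\vee V:=F^*$.
\end{definition}

\begin{lemma}[Joins]\label{lem:join}
The join is monotone in each argument, and $U\vee V=U^*$ if $V\subset U$. Moreover
$$P(U\vee V)=P(U)\cap P(V).$$
\end{lemma}
\begin{proof}
Only the formula needs proof, and it is clear if $U^*$ or $V^*$ is $\Delta'$. Otherwise, lift a base point on
$\partial\Delta'$ to the universal cover of $\Delta'-K$. Consider the components containing it of the preimages of
$\Delta'-U^*$ and $\Delta'-V^*$. Both are convex, so their intersection is connected. It is therefore
the corresponding component of the preimage of $\Delta'-F$. Finally, an element of $\Pi$ lies in $P(U)$, $P(V)$ or $P(F)$
exactly when it keeps the lifted base point in the corresponding component.
\end{proof}

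To replace casings by geodesic ones in families, we use the following well-known lemma.

\begin{lemma}[Stabilizers]\label{lem:stabilizer}
Let $\Sigma$ be a compact connected planar surface, and let $c_1,\dots,c_p$ be disjoint, homotopically
nontrivial simple closed curves in its interior. The subgroup of $\Homeo_0(\Sigma)$ preserving every $c_i$ is
contractible.
\end{lemma}
\begin{proof}
The subgroup fibers over $\prod\Homeo^+(c_i)$, which is homotopy equivalent to a $p$-torus. By (S1), applied to
the pieces obtained by cutting along the curves, the fiber has contractible components. Its group of components is the
kernel of the map from the product of the mapping class groups of the pieces to that of $\Sigma$. This kernel is
$\Z^p$, with basis the products of opposite Dehn twists on the two sides of each $c_i$
\cite[\S3.6]{FM}. A full rotation of $c_i$ maps to the $i$th basis element under the connecting
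homomorphism, which is therefore an isomorphism.
\end{proof}

Since $f_0$ has no critical point in $K$, we can fix a casing $N$ such that $f_0$ is injective on each of its
disks. Call a casing $U$ {\em fine} if $U^*\subset N^*$. If $D$ is a disk of a fine casing, then $f_0$ is injective
on $D\cap K$, and $\varphi$ is injective on every conjugate of $\pi_1(D-K)$ in $\Pi$.

\section{$K(\pi,1)$}

\begin{proposition}[Interpolation]\label{prop:interpolation}
Let $T$ be a compact polyhedron. Let $f_t^-$ and $f_t^+$, $t\in T$, be families in $\Sh_d$ which have
families of markings $\psi_t^\pm$, for the same $R$. Then the two families are homotopic in $\Sh_d$.
\end{proposition}
\begin{proof}
Put $g_t^\pm:=(\psi_t^\pm)^{-1}f_t^\pm\psi_t^\pm$.

\medskip\noindent{\em Step 1: depth functions.}
Define
$$H^\pm_t:=1+2\log_d\frac{\log R}{G_{f^\pm_t}\circ\psi^\pm_t}\;:\;\C\to(-\infty,\infty].$$
These functions are jointly continuous, are infinite exactly on $K$, and satisfy
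\begin{equation}\label{eq:depth}
H_t^\pm\circ g_t^\pm=H_t^\pm-2 .
\end{equation}
For $s\le1$ the set $\{H_t^\pm\ge s\}$ is a round disk independent of $t$ and of the sign. It is $\Delta'$ for
$s=1$ and $\Delta$ for $s=-1$. For all $s$ outside a discrete set, $\{H_t^\pm\ge s\}$ is a casing of $K$,
by the maximum principle.

By compactness, choose an integer $m\ge1$ and then $C>0$ so that for all $t$ and both signs
$$\{H_t^\pm\ge m\}\subset N,\qquad\{H^\pm_t\ge C\}\subset\{H_t^\mp\ge m+2\}.$$
Let $Z:=T\times[-C,C]$, and for $\zeta=(t,c)\in Z$ put
$$H^-_\zeta:=H^-_t-\max(c,0),\qquad H_\zeta^+:=H_t^+-\max(-c,0).$$
At each point of $Z$, at least one of the two functions is unshifted.

\medskip\noindent{\em Step 2: nested casings.}
Let $n:=\dim Z$ and $\delta:=1/(4n+8)$. Triangulate $Z$, with its two ends as subcomplexes, so finely that
each function $\min(H_\zeta^\pm,m+5)$ varies by less than $\delta$ in the supremum norm as $\zeta$ ranges over a
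simplex. After a barycentric subdivision, we can color the vertices $1,\dots,n+1$ so that adjacent
vertices have different colors. For a vertex $v$ of color $a$, choose $s_v$ within $\delta$ of $a/(n+2)$ such that the sets
$$A^\pm_{v,j}:=\{H_v^\pm\ge j+s_v\}\qquad(j=0,1,2,\dots)$$
are all casings. Call $j+s_v$ the {\em level} of the pair $(v,j)$. As $v$ ranges over a simplex, distinct pairs have levels more
than $\delta$ apart. So the casings $A^-_{v,j}$ with $j\le m+1$ are strictly nested in order of level, and so
are the $A^+_{v,j}$.

Let $U_{v,0}$ be the round disk $\{H_t^\pm\ge s_v\}$, so that $\Delta\Supset U_{v,0}\Supset\Delta'$. For
$1\le j\le m+1$, let $U_{v,j}$ be obtained from $A^-_{v,j}\vee A^+_{v,j}$ by removing a boundary collar of
hyperbolic width $\epsilon(j+s_v)$, for a fixed small $\epsilon>0$. One of the casings $A^\pm_{v,0}$ equals $U_{v,0}$, so by
Lemma~\ref{lem:join} we have $P(U_{v,j})=P(A^-_{v,j})\cap P(A^+_{v,j})$ for all $j$, including $j=0$.
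The new casings have three properties.
\begin{enumerate}
\item[(a)] As $v$ ranges over a simplex, the $U_{v,j}$ are strictly nested in order of level. This follows
from monotonicity of the join and the choice of collars.
\item[(b)] $\varphi P(U_{v,j+1})\subset P(U_{v,j})$. Indeed, by \eqref{eq:depth} this holds for the casings $A^-$ and
for the casings $A^+$, because both $g_t^-$ and $g_t^+$ induce $\varphi$.
\item[(c)] $U_{v,m}$ and $U_{v,m+1}$ are fine, because both $A^\pm_{v,m}$ lie in $N$.
\end{enumerate}

\medskip\noindent{\em Step 3: carriers.}
Choose a finite set $Q\subset K$ so large that $Q$ and $Q':=f_0^{-1}Q$ both meet every disk of every $U_{v,j}$.
The maps $g_t^\pm$ agree on $K$ and on $\Pi$, so they all lie in one space $X=X(u,Q)$, with no critical
values in $Q$. Define
$$X_v:=\{g\in X:\ g^{-1}(U_{v,j})\subset\inte U_{v,j+1}\text{ for }0\le j\le m\}.$$
Given a simplex $\sigma$, list the casings $U_{v,j}$ with $v\in\sigma$ and $j\le m$ in order of level, and pair each with
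$U_{v,j+1}$. By (a) and (b), Theorem~\ref{thm:slicing}(2) applies. So $\bigcap_{v\in\sigma}X_v$ is contractible.

We claim that $X_v\subset\TT_R$. Let $g\in X_v$. A point outside $\inte U_{v,m+1}$ lies outside
$U_{v,0}\supset\Delta'$ after $m+1$ iterates, so
\begin{equation}\label{eq:escape}
\C-\inte U_{v,m+1}\subset\Omega_g .
\end{equation}
Suppose that a disk $D$ of $U_{v,m}$ contained a critical value. Enlarge $D$ slightly to an open disk
whose preimage still lies in $U_{v,m+1}$. Some component of this preimage maps with degree at least $2$. It
therefore contains two distinct points of $Q'$ lying over the same point of $Q\cap D$. But this component lies in a
single disk of $U_{v,m+1}$, and $g=f_0$ on $Q'$. This contradicts (c). So the critical values lie outside
$U_{v,m}$, and they escape by \eqref{eq:escape}.

\medskip\noindent{\em Step 4: the ends.}
Identify $T$ with $T\times\{-C\}$. For a vertex $v$ of this end and $j\le m+1$, the choice of $C$ gives
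$A^+_{v,j}\subset A^-_{v,j}$. So $U_{v,j}$ is isotopic to $A^-_{v,j}$, and $U_{v,0}=A^-_{v,0}$.

Let $v$ range over a simplex of this end, and let $1\le j\le m+1$. The two systems of disjoint curves
$\partial A^-_{v,j}$ and $\partial U_{v,j}$ in $\inte\Delta'-K$ are isotopic curve by curve, and parallel curves occur in the same order in both. So the
systems are ambient isotopic. There are finitely many simplices, so all these isotopies are supported in one
surface $\Sigma$, obtained from $\Delta'$ by removing the interior of a small casing.

Let $\Theta_v$ be the set of $\theta\in\Homeo_0(\Sigma)$, extended by the identity, with
$\theta(A^-_{v,j})=U_{v,j}$ for all $j\le m+1$. The intersection of the $\Theta_v$ over a simplex is a coset of a
stabilizer as in Lemma~\ref{lem:stabilizer}, so it is contractible. Lemma~\ref{lem:carrier} gives a family
$\theta_t$, $t\in T$, with $\theta_t\in\Theta_v$ whenever $t\in\st(v)$. For such $t$, and for $j\le m$, equation
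\eqref{eq:depth} gives
$$(g^-_t)^{-1}(A^-_{v,j})\subset\{H^-_t>j+s_v+2-\delta\}\subset\inte A^-_{v,j+1}.$$
Hence $\theta_tg_t^-\theta_t^{-1}\in X_v$. The straightening of this map is still $f_t^-$. The other end is
treated in the same way.

\medskip\noindent{\em Step 5: conclusion.}
By Lemma~\ref{lem:carrier}, the two conjugated families extend to a family $g_\zeta$, $\zeta\in Z$, with
$g_\zeta\in X_v$ for $\zeta\in\st(v)$. This family lies in $\TT_R$. By Lemma~\ref{lem:straighten}, its straightening
is a homotopy in $\Sh_d$ from $f^-_t$ to $f_t^+$.
\end{proof}

\begin{theorem}[$K(\pi,1)$]\label{thm:aspherical}
For every $d\ge2$, the space $\Sh_d$ is a $K(\pi,1)$, and $\Mon:\pi_1(\Sh_d,f_0)\to\Mod(K)$ is injective.
\end{theorem}
\begin{proof}
Take a based map $S^k\to\Sh_d$, with trivial monodromy if $k=1$. By Lemma~\ref{lem:marking}, this map and the constant map
both have families of markings. By Proposition~\ref{prop:interpolation} they are homotopic.
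\end{proof}

\section{Fundamental Groups}

It remains to find the image of $\Mon$. The maps $g_\zeta$ constructed above need not preserve $K$, so
they control the monodromy only down to a finite depth. The next lemma shows that this suffices.

\begin{lemma}[Propagation]\label{lem:propagation}
Let $V\Subset U$ be casings of $K$, with $U$ fine and $\varphi P(V)\subset P(U)$. Let
$\iota:\C-\inte V\to\C-K$ be an embedding, asymptotic to the identity at infinity, such that
$\iota_*\varphi=\varphi\iota_*$ on $P(V)$. If $\iota_*$ is the identity on $P(U)$, then it is the identity on $P(V)$.
\end{lemma}
\begin{proof}
Let $D$ be a disk of $U$, joined to the base point by a path outside $U$. This path determines a subgroup
$\Pi_D:=\pi_1(D-K)$ of $\Pi$, and an element $b:=[\partial D]\in P(U)$. Let $D_1$ be the disk bounded by
$\iota(\partial D)$, and define $\Pi_{D_1}$ using the image of the path. Since $\iota_*b=b$, the disks $D$ and $D_1$
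are isotopic by (S4). So $\Pi_{D_1}=a\Pi_Da^{-1}$ for some $a$ which commutes with $b$. The group $\Pi$ is free and $b$ is not a
proper power, so $a$ is a power of $b$. Thus $\Pi_{D_1}=\Pi_D$.

The map $\iota$ takes $D-\inte V$ into $D_1$. So for $x\in\pi_1(D-\inte V)$, both $x$ and $\iota_*x$ lie in $\Pi_D$.
Since $\varphi x\in P(U)$, we have $\varphi\iota_*x=\iota_*\varphi x=\varphi x$. But $\varphi$ is injective on $\Pi_D$, so
$\iota_*x=x$. As $D$ varies, these elements $x$ together with $P(U)$ generate $P(V)$.
\end{proof}

\begin{theorem}[Centralizer]\label{thm:centralizer}
Monodromy is an isomorphism from $\pi_1(\Sh_d,f_0)$ to
$$\{\beta\in\Mod(K):\ \beta_*\varphi=\varphi\beta_*\}.$$
\end{theorem}
\begin{proof}
Only surjectivity remains. Let $\beta$ be a compactly supported homeomorphism preserving $K$ whose action
commutes with $\varphi$, and let $\kappa$ be the cutoff of $w_{f_0}$. For large $R$, both $\psi^-:=\kappa$ and
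$\psi^+:=\kappa\beta$ are markings of $f_0$. Run the proof of Proposition~\ref{prop:interpolation} with $T$ a point.
We obtain a path $g_c$, $c\in[-C,C]$, with straightenings $(\hat f_c,h_c)$, where $\hat f_c$ is a loop based at $f_0$.
Let $\eta_c$ be an isotopy covering this loop, so that its monodromy is $\eta_C$. Put
$$\iota_c:=\eta_c^{-1}h_c:\Omega_{g_c}\to\C-K .$$

Let $v$ be a vertex. By \eqref{eq:escape}, for $c\in\st(v)$ the embedding $\iota_c$ induces a homomorphism
$P(U_{v,m+1})\to\Pi$. By continuity, this homomorphism does not depend on $c\in\st(v)$. We check that it commutes with $\varphi$.
The map $\iota_c$ conjugates $g_c$ to $\eta_c^{-1}\hat f_c\eta_c$, which induces $\varphi$. The homomorphism
$P(U_{v,m+1})\to P(U_{v,m})$ induced by $g_c$ is also $\varphi$, because $g_c\in X$ and $P(U_{v,m})$ injects into
$\pi_1(\C-Q)$.

We claim that $(\iota_c)_*$ is the identity on $P(U_{v,m+1})$ for $c\in\st(v)$. At the first vertex this holds because
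$\iota_{-C}=\kappa\theta^{-1}$, with $\theta$ isotopic to the identity. Suppose it holds for $v$. Let $w$ be the next vertex, and
$c$ the midpoint of the edge between them. Then $(\iota_c)_*$ is the identity on $P(U_{w,m})\subset P(U_{v,m+1})$. By
Lemma~\ref{lem:propagation} it is the identity on $P(U_{w,m+1})$. This proves the claim.

At the last vertex $v$ we have $\iota_C=\eta_C^{-1}\kappa\beta\theta^{-1}$, again for some $\theta$ isotopic to the
identity. This map is defined on all of $\C-K$. Its action commutes with $\varphi$, and is the identity on
$P(U_{v,m+1})=P(A^+_{v,m+1})$. Apply Lemma~\ref{lem:propagation} successively to the fine casings
$A^+_{v,j}$, $j\ge m+1$. These shrink down to $K$, so $\iota_C$ acts trivially on $\Pi$. By (S4), $\eta_C=\beta$ in $\Mod(K)$.
\end{proof}

\begin{corollary}\label{cor:group}
For every $d\ge 2$, the group $\pi_1(\Sh_d)$ is left-orderable and residually finite, and has cohomological
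dimension $d-1$.
\end{corollary}
\begin{proof}
The group $\Mod(K)$ is left-orderable \cite{Planar}, and hence so are its subgroups. This consequence of
injectivity was anticipated in \cite{Sausages}.

Let $Q_n\subset K$ be the preimage under $f_0^n$ of the set of fixed points of $f_0$. Monodromy preserves each $Q_n$, and so
defines homomorphisms from $\pi_1(\Sh_d)$ to the braid groups $\Mod(Q_n)$. A nontrivial element $\beta$ moves some
$x\in\Pi$. Both $x$ and $\beta_*x$ lie in some $P(U)$, which injects into $\pi_1(\C-Q_n)$ for large $n$. So $\beta$
survives in a braid group, and braid groups are residually finite.

The dimension is at most $d-1$, by Theorem~\ref{thm:aspherical} and because $\Sh_d$ has the homotopy type of a
$(d-1)$-complex \cite{Butcher,DeMarco}. For the lower bound, let $Y_0$ be a compact deformation retract of the space of
normalized polynomials with distinct roots. For large $\lambda>0$, the map $p\mapsto\lambda^dp(z/\lambda)$ takes $Y_0$ into $\Sh_d$.
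The fixed points of the image of $p$, divided by $\lambda$, are uniformly close to the roots of $p$. So the composition
$$B_d=\pi_1(Y_0)\to\pi_1(\Sh_d)\to\Mod(Q_0)\cong B_d$$
is an isomorphism. Hence $\pi_1(\Sh_d)$ contains $B_d$, which contains $\Z^{d-1}$.
\end{proof}

\begin{remark}[Curvature]\label{rem:cat0}
Calegari also asks whether Hurwitz varieties have locally $\CAT(0)$ models. By Theorem~\ref{thm:hurwitz},
each component is homotopy equivalent to a covering space of a $K(B_n,1)$. So if infinite complexes are allowed, that
question is equivalent to its special case for the braid groups. Likewise, a locally $\CAT(0)$ model for $\Sh_d$ would have
a cover which is a locally $\CAT(0)$ model for $K(B_d,1)$. The arguments of this paper do not produce such metrics.
\end{remark}

\end{document}
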